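\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Instability of Abrikosov lattices under random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

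\begin{abstract}
We consider the Ginzburg--Landau energy of a superconductor in dimension $d=2$ or $3$ whose critical temperature is perturbed by a short-range Gaussian random field of strength $\delta$. The Ginzburg--Landau parameter, the magnetic field and the boundary conditions are arbitrary. We prove Larkin's prediction of 1970 that arbitrarily weak disorder destroys the translational order of the Abrikosov lattice: almost surely, no ground state has a Bragg peak. More precisely, a state whose density has Bragg amplitude $m$, on a sufficiently large scale beyond the Larkin length $\delta^{-2/(4-d)}$, exceeds the ground state energy by at least $c\,\delta^{4/(4-d)}m^p$ per unit volume, for any $p>4/(4-d)$. The powers of $\delta$ are those of the Larkin--Ovchinnikov theory. The limiting power of $m$ is optimal for $d=2$, and for $d=3$ it is the one given by the variational theory of the Bragg glass.
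\end{abstract}

\section{Introduction}

\subsection{Background}

A magnetic field enters a type II superconductor in the form of vortices. Abrikosov \cite{Abr} found solutions of the Ginzburg--Landau equations in which the vortices form a lattice; see \cite{Odeh,TS} for existence proofs. Sigal and Tzaneteas determined, near the second critical field, when these lattices are stable under perturbations with the same periodicity \cite{ST1}. They later treated finite-energy perturbations satisfying a parity condition \cite{ST2}. Very recently the triangular lattice was shown to be optimal in two limiting models: for the Coulomb renormalized energy of \cite{SS} in \cite{OA1}, and, building on \cite{OA2}, in the lowest Landau level in \cite{DS,LLL}. All of this work concerns a perfectly homogeneous material.

Real superconductors contain impurities, and Larkin \cite{La} predicted that the lattice does not survive them, however weak they are. His estimate is the following. Displacing the vortices by one lattice spacing in a region of size $R$ costs an elastic energy of order $R^{d-2}$. It can gain an energy of order $\delta R^{d/2}$ from disorder of strength $\delta$. For $d<4$ the gain prevails beyond the \emph{Larkin length}
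\begin{equation}\label{Rc}
R_c:=\delta^{-2/(4-d)},
\end{equation}
and the energy per unit volume at stake is $R_c^{-2}$. This is the basis of the theory of collective pinning \cite{LO,BFGLV}. It was later predicted that for $d=3$ translational correlations decay beyond $R_c$ only as a power of the distance, a phase called the Bragg glass \cite{Na,GL}. These predictions were derived from elastic models by perturbation theory, replicas or the renormalization group. Rigorous work on the Ginzburg--Landau model with pinning, such as \cite{ASS,DRS}, addresses other questions. To our knowledge, Larkin's prediction has not been proved for this model in any regime.

We prove it for the full Ginzburg--Landau energy. For $d=2,3$, every $\kappa>0$, every applied field and every $\delta\in(0,1]$, we show that
\begin{itemize}
\item[(i)] \emph{almost surely, no ground state of an infinite sample has a Bragg peak at a wave vector present in the disorder;}
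\item[(ii)] \emph{in ground states, translational order is lost by the scale $R_c$, up to a logarithm, and decays at least as a power of the distance beyond it;}
\item[(iii)] \emph{a state which resembles an Abrikosov lattice beyond that scale has an excess energy of at least $cR_c^{-2}$ per unit volume.}
\end{itemize}
We assume nothing about the ground states of the homogeneous material, and dislocations and grain boundaries are allowed. The remainder of this section introduces the model and states the results precisely.

\subsection{Ginzburg--Landau equations}

Let $d\in\{2,3\}$ and let $\Omega\subset\R^d$ be a bounded open set of volume $V$. A \emph{state} is a pair $u=(\Psi,A)\in H^1_{\rm loc}(\Omega;\C\times\R^d)$ for which the Ginzburg--Landau energy
\begin{equation}\label{E0}
\E^0_\Omega(u)=\frac12\int_\Omega\Big\{|\nabla_A\Psi|^2+|\curl A-H|^2+\frac{\kappa^2}{2}(1-|\Psi|^2)^2\Big\}
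\end{equation}
is finite. Here $\nabla_A=\nabla-iA$, $\kappa>0$, and $H$ is the constant applied field, a number for $d=2$ and a vector for $d=3$. We write $\rho=|\Psi|^2$ for the density of Cooper pairs. Critical points of \eqref{E0} solve
\begin{equation}\label{GLE}
-\Delta_A\Psi=\kappa^2(1-|\Psi|^2)\Psi,\qquad \curl^*\curl A=\Im(\bar\Psi\nabla_A\Psi).
\end{equation}

All boundary conditions can be treated at once. Fix $M>0$. A non-random set $\cC$ of states is \emph{admissible} if
\begin{itemize}
\item[(A1)] any state which agrees with an element of $\cC$ outside a compact subset of $\Omega$ belongs to $\cC$;
\item[(A2)] $\cC$ contains a state $u_0$ with $\E^0_\Omega(u_0)\le MV$.
\end{itemize}
Examples are the set of all states, the gauge-periodic states of given flux on a large cell $\Omega$, and the states which coincide with a given Abrikosov lattice near $\partial\Omega$.

\subsection{Symmetries}\label{sec:sym}

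The energy is invariant under the gauge transformations $(\Psi,A)\mapsto(e^{i\varphi}\Psi,A+\nabla\varphi)$. We will also use an approximate symmetry. A volume-preserving diffeomorphism $\Phi$ of $\R^d$, equal to the identity outside a compact subset of $\Omega$, acts on states by
\begin{equation}\label{push}
\Phi_*u=\big(\Psi\circ\Phi^{-1},\ (D\Phi^{-1})^T\,A\circ\Phi^{-1}\big).
\end{equation}
This action preserves admissible sets and the norm $\|\rho\|_{L^2}$. It changes the energy little when $D\Phi$ is close to the identity.

\subsection{Abrikosov lattices}\label{sec:lat}

An \emph{Abrikosov lattice} is a smooth solution $(\Psi_*,A_*)$ of \eqref{GLE} on $\R^2$, with $\Psi_*\not\equiv0$, which is periodic with respect to a lattice up to gauge transformations and has non-zero flux per cell. For $d=3$ we extend it as a constant in the third variable. Since $\Psi_*$ has zeros, its density is a non-constant periodic function,
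\begin{equation}\label{series}
\rho_*(x)=\sum_q a_qe^{iq\cdot x},
\end{equation}
where $q$ runs over the reciprocal lattice. The coefficients $a_q$ with $q\neq0$ are its Bragg amplitudes.

To measure such order in an arbitrary state, let $Q(x,r)$ be the open cube with centre $x$ and side $2r$, and put
\[
\chi(x)=\prod_{i=1}^d(1-|x_i|)_+,\qquad \chi^R_j(x)=\chi(x/R-j),\quad j\in\Z^d .
\]
The functions $\chi^R_j$ form a partition of unity. Each vanishes outside $Q(Rj,R)$, has integral $R^d$ and is $2/R$-Lipschitz. We call $j$ a \emph{window} if $Q(Rj,2R)\subset\Omega$. Fix a compact set $\Sigma\subset\R^d\setminus\{0\}$ of wave vectors. The \emph{Bragg amplitude of $u$ on the scale $R$} is
\begin{equation}\label{m}
m_{R,\Omega}(u)=\frac1V\sum_{\text{windows }j}\ \max_{k\in\Sigma}|\hat\rho_j(k)|,\qquad
\hat\rho_j(k)=\int\chi^R_j\,\rho\,e^{-ik\cdot x}\,dx .
\end{equation}
The wave vector and the phase may change from one window to the next. Hence $m_{R,\Omega}$ also detects polycrystals and slowly distorted lattices.

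\subsection{Random perturbations}

We use the standard model of a randomly varying critical temperature \cite{BFGLV}. Let $W$ be Gaussian white noise on $\R^d$, let $U$ be a smooth real function supported in the unit ball, and put $\eta=U*W$. For $\delta\in(0,1]$ the energy of the disordered material is
\begin{equation}\label{E}
\E_\Omega(u)=\E^0_\Omega(u)+\delta\int_\Omega\eta\,|\Psi|^2 .
\end{equation}
We assume throughout that
\begin{equation}\label{Uhat}
\hat U(k):=\int U(x)e^{-ik\cdot x}dx\neq0\qquad\text{for all }k\in\Sigma .
\end{equation}
If $\hat U$ has no zeros, then $\Sigma$ is arbitrary. Constants $c,C>0$ may depend on $d,\kappa,H,U,\Sigma,M$ and on the exponents $p,\eps$ below. They never depend on $\delta$, $R$, $\Omega$ or $\cC$.

\subsection{Instability under random perturbations}

Our main result says that translational order costs energy.

\begin{theorem}\label{thm:main}
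Let $d\in\{2,3\}$ and $p>4/(4-d)$. There are $c,C>0$ such that the following holds for every $\delta\in(0,1]$, every $\Omega$, every admissible set $\cC$ and every $R\ge2$. Outside an event of probability at most $2R^{-V/R^d}$, all $u\in\cC$ satisfy
\begin{equation}\label{main}
\frac{\E_\Omega(u)-\inf_\cC\E_\Omega}{V}\ \ge\ \frac1{R_c^2}\Big[c\,\min\{m_{R,\Omega}(u),1\}^p-C\Big(\frac{R_c}{R}\Big)^{d/2}\sqrt{\log R}\,\Big].
\end{equation}
Outside the same event, all minimizers satisfy
\begin{equation}\label{decay}
m_{R,\Omega}(u)\le C\Big[\Big(\frac{R_c}{R}\Big)^{d/2}\sqrt{\log R}\,\Big]^{1/p}.
\end{equation}
\end{theorem}

Thus the amplitude in a minimizer decays at least like $R^{-1/2+o(1)}$ for $d=2$ and $R^{-3/8+o(1)}$ for $d=3$, even if a perfect lattice is imposed at the boundary.

For the next statement fix an Abrikosov lattice and $q_*\ne0$ with $a_*:=|a_{q_*}|>0$ in \eqref{series}. Take $\Sigma=\{|k|=|q_*|\}$, and let $n_w$ be the number of windows.

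\begin{corollary}\label{cor:lat}
There are $c,C>0$, depending also on the lattice, with the following property. Let $R\ge CR_c(\log 2R_c)^{1/d}$ and $n_wR^d\ge V/2$. Outside the event of Theorem \ref{thm:main}, every $u\in\cC$ for which there are rigid motions $T_j$ with
\begin{equation}\label{close}
\frac1{n_wR^d}\sum_{\text{\rm windows }j}\int\chi_j^R\,|\rho-\rho_*\circ T_j|\le\frac{a_*}2
\end{equation}
satisfies $\E_\Omega(u)\ge\inf_\cC\E_\Omega+c\,\delta^{4/(4-d)}V$.
\end{corollary}

The threshold $a_*/2$ does not depend on $\delta$. In this sense no Abrikosov lattice is stable as a ground state under arbitrarily small random perturbations of the material.

Finally, let the superconductor fill $\R^d$, and write $Q_L=Q(0,L)$. A \emph{ground state} is a pair $u\in H^1_{\rm loc}(\R^d;\C\times\R^d)$ which minimizes $\E_{Q_L}$, for every $L$, among the states equal to $u$ outside a compact subset of $Q_L$. Its \emph{energy density} is $\limsup_{L\to\infty}\E^0_{Q_L}(u)/|Q_L|$.

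\begin{theorem}\label{thm:entire}
Let $\delta\in(0,1]$ and $p>4/(4-d)$. Almost surely, the following holds for every ground state $u$ of finite energy density. For every integer $R\ge2$, the quantity $\limsup_{L\to\infty}m_{R,Q_L}(u)$ is bounded by the right side of \eqref{decay}, with $C$ depending also on the energy density. Moreover,
\begin{equation}\label{nobragg}
\lim_{L\to\infty}\ \sup_{k\in\Sigma}\ \frac1{|Q_L|}\Big|\int_{Q_L}|\Psi|^2e^{-ik\cdot x}dx\Big|=0 .
\end{equation}
\end{theorem}

The length $R_c$ and the energy $R_c^{-2}$ in \eqref{main} are those of \cite{La,LO}. For $d=2$ the power $p$ cannot be taken below $2$; see the end of Subsection \ref{sec:inst}. For $d=3$ we can compare it, heuristically, with the Bragg glass. If correlations decay like $r^{-\sigma}$, then straightening the lattice beyond a scale $r$ produces an amplitude $m\sim r^{-\sigma/2}$ at a cost $r^{-2}\sim m^{4/\sigma}$ per unit volume. In this picture \eqref{main} says that $\sigma\ge1$. The variational calculation in \cite{GL} gives $\sigma=1$, and the renormalization group gives about $1.1$.

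Our results have limits. They concern energies, so they do not exclude ordered metastable states. They do not show that order persists below $R_c$. The decay exponent in \eqref{decay} is smaller than the predicted one, and the proof uses that the disorder is Gaussian.

The closest rigorous results concern spin systems in a random field. The counterpart of Larkin's prediction for these systems is due to Imry and Ma \cite{IM}. It was proved by Aizenman and Wehr \cite{AW}, and power-law bounds for continuous symmetries in $d\le3$ were obtained by Dario, Harel and Peled \cite{DHP}. There the symmetry acts on spins at fixed sites, while here it moves space, the gauge field and the disorder. From these works we take the use of convexity and of slow twists. Averaging two opposite deformations is a device from the proof of the Mermin--Wagner theorem in \cite{Pf}. Moving the disorder with the state is the statistical tilt symmetry, used for random surfaces in \cite{DEHP}. Lemma \ref{lem:abs} is a relative of the Schwartz--Soffer inequality \cite{ScS}; see \cite{Fe} for related exponent inequalities in the physics literature. The main new step is a recursion over scales, Proposition \ref{prop:rec}, which leads to the power $4/(4-d)$.

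In Section \ref{sec:proof} we derive Theorem \ref{thm:main} and Corollary \ref{cor:lat} from an estimate on the response of the minimal energy to an oscillating potential. That estimate is established in Section \ref{sec:resp}. Theorem \ref{thm:entire} is proved in the Appendix.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We fix $\Omega$ and $\cC$, drop $\Omega$ from the notation, and write $\|\cdot\|$ for the norm of $L^2(\Omega)$. By a \emph{colour} we mean one of the $N:=5^d$ classes of $\Z^d$ modulo $5\Z^d$.

\subsection{Truncation}

Convolution with $U$ has norm at most $\|U\|_{L^1}$ on $L^2$. Hence the Gaussian concentration inequality (see \cite{Le}) gives, for every $\lambda$-Lipschitz function $f:L^2(\Omega)\to\R$ and every $r>0$,
\begin{equation}\label{conc}
\Pb\big(f(\eta)>\Ex f(\eta)+r\big)\le\exp\Big(-\frac{r^2}{2\lambda^2\|U\|_{L^1}^2}\Big).
\end{equation}
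Since $\Ex\|\eta\|^2=\|U\|_{L^2}^2V$, there is a constant $C_0$ such that
\begin{equation}\label{eta}
\|\eta\|\le C_0V^{1/2}\qquad\text{outside an event of probability at most }e^{-V}.
\end{equation}
We have $\E^0(u)\ge\frac{\kappa^2}4\|1-\rho\|^2$. So if \eqref{eta} holds and $\|\rho\|=aV^{1/2}$ with $a\ge1$, then $\E(u)\ge[\frac{\kappa^2}4(a-1)^2-C_0a]V$, while $\E(u_0)\le CV$. Therefore there is a constant $M_1$ such that the set
\[
\cC':=\{u\in\cC:\ \|\rho\|\le M_1V^{1/2}\}
\]
contains $u_0$ and, whenever \eqref{eta} holds,
\begin{equation}\label{outside}
\E(u)\ge\inf_\cC\E+V\qquad\text{for all }u\in\cC\setminus\cC'.
\end{equation}
It thus suffices to consider states in $\cC'$. For real $\zeta\in L^2(\Omega)$ define
\[
F(\zeta)=\inf_{u\in\cC'}\Big\{\E^0(u)+\int_\Omega\zeta\rho\Big\}.
\]
The function $F$ is concave and $M_1V^{1/2}$-Lipschitz, and $F(\delta\eta)\ge\inf_\cC\E$.

\subsection{Response}

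Let $h\in L^2(\Omega)$ be real and extended by zero. The \emph{response} to $h$ is the mean energy gained by adding the potential $U*h$:
\[
G(h)=\Ex\big[F(\delta\eta)-F(\delta\eta+U*h)\big].
\]
By the properties of $F$,
\begin{equation}\label{G}
G\text{ is convex},\qquad G(0)=0,\qquad |G(h)-G(h')|\le CV^{1/2}\|h-h'\| .
\end{equation}

We consider functions $h$ which nearly change sign under a short translation. Put
\[
v_0=\max_{k\in\Sigma}\pi/|k|,\qquad \ell_0=\max\{1,v_0\}.
\]
For $\ell\ge1$ let $\cP(\ell)$ be the set of measurable functions $h:\R^d\to[-1,1]$ such that
\begin{itemize}
\item[(P1)] $Q(x,4\ell)\subset\Omega$ whenever $h(x)\ne0$;
\item[(P2)] for every $y\in\R^d$ there is $v\in\R^d$ with $|v|\le v_0$ and $|h(x+v)+h(x)|\le2v_0/\ell$ for all $x\in Q(y,3\ell)$.
\end{itemize}
These sets decrease as $\ell$ grows, and they are invariant under multiplication by numbers in $[-1,1]$. The average of $\delta W$ over a cube of side $\ell$ has standard deviation
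\[
t_\ell:=\delta\ell^{-d/2}=R_c^{-2}(R_c/\ell)^{d/2}.
\]
The following theorem is proved in Section \ref{sec:resp}.

\begin{theorem}\label{thm:resp}
For every $\eps\in(0,1)$ there is a constant $C$ such that
\[
G(t_\ell h)\le CVR_c^{-2}(R_c/\ell)^{2-\eps}\qquad\text{for all }\ell\ge R_c\text{ and }h\in\cP(\ell).
\]
\end{theorem}

An ordered state would gain an energy linear in the amplitude $t$ of the potential. Theorem \ref{thm:resp} bounds the gain by $t^{(4-2\eps)/d}$, which is smaller because $d<4$.

\subsection{Energy of ordered states}

We may assume that $R\ge4\ell_0R_c$ and that there is at least one window. Otherwise the right side of \eqref{main} is negative when $c\le1$ and $C$ is large. Choose $\eps\in(0,1/2)$ so small that
\begin{equation}\label{beta}
\beta:=\frac{4-d}2-\eps\qquad\text{satisfies}\qquad 1+\frac d{2\beta}\le p .
\end{equation}

Let $\Sigma_R\subset\Sigma$ be an $R^{-2}$-dense set with at most $CR^{2d}$ points. Let $\cH$ be the set of functions
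\begin{equation}\label{probe}
h(x)=\sum_{j\in J}\chi^R_j(x)\Re\big(\omega_je^{-ik_j\cdot x}\big),\qquad k_j\in\Sigma_R,\quad\omega_j\in\{\pm1,\pm i\},
\end{equation}
where $J$ is the set of windows of one colour. Since $1\le n_w\le V/R^d$,
\begin{equation}\label{card}
\log|\cH|\le CVR^{-d}\log R .
\end{equation}

\begin{lemma}\label{lem:probe}
We have $\cH\subset\cP(R/4)$. For every $u\in\cC'$ there is $h\in\cH$ with
\begin{equation}\label{test}
\int_\Omega\rho\,(U*h)\le-c_1V\,m_R(u)+CV/R .
\end{equation}
\end{lemma}

\begin{proof}
Property (P1) follows from the definition of a window. For $x\in Q(y,3R/4)$ and $|v|\le v_0$, both $x$ and $x+v$ lie in $Q(y,R)$. This cube meets at most one of the cubes $Q(Rj,R)$, $j\in J$. If it meets none, (P2) is trivial. If it meets the one with index $j$, take $v=\pi k_j/|k_j|^2$. Then $|h(x+v)+h(x)|\le|\chi_j^R(x+v)-\chi_j^R(x)|\le2v_0/R$, which gives (P2).

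Given $u$, choose a colour which contributes at least $m_R(u)/N$ to the sum in \eqref{m}. We have $|\hat\rho_j(k)|=|\int\chi_j^R\rho\,e^{-ik\cdot(x-Rj)}|$, so we can choose $k_j\in\Sigma_R$ with
\[
|\hat\rho_j(k_j)|\ge\max_{k\in\Sigma}|\hat\rho_j(k)|-CR^{-1}\int\chi_j^R\rho .
\]
Next, $U*(\chi_j^Re^{-ik\cdot x})$ differs from $\hat U(-k)\chi_j^Re^{-ik\cdot x}$ by a function which is bounded by $C/R$ and vanishes outside $Q(Rj,R+1)$. Since $\int_\Omega\rho\le M_1V$, it follows that
\[
\int_\Omega\rho\,(U*h)\le\sum_{j\in J}\Re\big(\omega_j\hat U(-k_j)\hat\rho_j(k_j)\big)+CV/R .
\]
Choose $\omega_j$ so that the $j$-th term is at most $-|\hat U(k_j)||\hat\rho_j(k_j)|/\sqrt2$. By \eqref{Uhat} this gives \eqref{test}.
\end{proof}

Let $\mathcal Y$ be the set of numbers $y\in\{1,2,4,\dots\}$ with $yR_c\le R/4$. For $h\in\cH$ and $\ell=yR_c$, $y\in\mathcal Y$, the map $\eta\mapsto F(\delta\eta)-F(\delta\eta+t_\ell U*h)$ is $2\delta M_1V^{1/2}$-Lipschitz and has mean $G(t_\ell h)$. We apply \eqref{conc} with
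\[
r=C_1\delta VR^{-d/2}\sqrt{\log R}=C_1VR_c^{-2}(R_c/R)^{d/2}\sqrt{\log R}.
\]
The right side of \eqref{conc} is then at most $\exp(-cC_1^2VR^{-d}\log R)$. By \eqref{card} and $|\mathcal Y|\le C\log R$, we can fix $C_1$ so that, outside an event of probability at most $R^{-V/R^d}$,
\begin{equation}\label{union}
F(\delta\eta)-F(\delta\eta+t_\ell U*h)\le G(t_\ell h)+r\qquad\text{for all such $h$ and $\ell$}.
\end{equation}
Since $e^{-V}\le R^{-V/R^d}$, the event on which \eqref{eta} or \eq{}ref{union} fails has the probability allowed in the theorem. We now work outside this event.

By \eqref{outside}, inequality \eqref{main} holds for $u\notin\cC'$ as soon as $c\le1$. Let $u\in\cC'$, put $\mu=\min\{m_R(u),1\}$, and take $h$ from Lemma \ref{lem:probe}. We may assume $\mu>0$. The definition of $F$ gives $\E(u)+t_\ell\int\rho\,(U*h)\ge F(\delta\eta+t_\ell U*h)$. Hence
\[
\E(u)-\inf_\cC\E\ \ge\ \E(u)-F(\delta\eta)\ \ge\ -t_\ell\int_\Omega\rho\,(U*h)-G(t_\ell h)-r .
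\]
We insert \eqref{test} and Theorem \ref{thm:resp}, which applies because $h\in\cP(R/4)\subset\cP(\ell)$. We have $t_\ell=R_c^{-2}y^{-d/2}$ and $y^{-d/2}/R\le y^{-2}$. So for every $y\in\mathcal Y$,
\begin{equation}\label{opt}
\frac{R_c^2}V\big(\E(u)-\inf_\cC\E\big)\ge y^{-d/2}\big(c_1\mu-C_2y^{-\beta}\big)-C_1(R_c/R)^{d/2}\sqrt{\log R}.
\end{equation}

Let $y$ be the smallest number in $\{1,2,4,\dots\}$ with $C_2y^{-\beta}\le c_1\mu/2$. Then $y\le C\mu^{-1/\beta}$, and \eqref{beta} gives $y^{-d/2}\mu\ge c\mu^p$. If $y\in\mathcal Y$, then \eqref{opt} gives \eqref{main}. If $y\notin\mathcal Y$, then $c\mu^p\le y^{-d/2}\le(4R_c/R)^{d/2}$, and the right side of \eqref{main} is negative for large $C$. This proves \eqref{main}.

By \eqref{outside}, a minimizer lies in $\cC'$, so it has $m_R\le M_1$. Hence \eqref{decay} follows from \eqref{main}. $\Box$

\subsection{Proof of instability}\label{sec:inst}

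We prove Corollary \ref{cor:lat}. Let $O_j$ be the linear part of $T_j$, and put $k_j=O_j^Tq_*\in\Sigma$. The series \eqref{series} converges absolutely, $\hat\chi(0)=1$, and $|\hat\chi(\xi)|\le C|\xi|^{-2}$. Therefore
\[
\Big|\int\chi^R_j\,(\rho_*\circ T_j)\,e^{-ik_j\cdot x}dx\Big|\ge R^d\Big(a_*-\sum_{q\ne q_*}\frac{C|a_q|}{R^2|q-q_*|^2}\Big)\ge\frac34a_*R^d
\]
for large $R$. With \eqref{close} and $n_wR^d\ge V/2$ this gives $m_R(u)\ge a_*/8$. The function $R^{-d}\log R$ decreases for $R\ge2$. So for $R\ge C'R_c(\log2R_c)^{1/d}$, the quantity $(R_c/R)^d\log R$ is at most $C(C')^{-d}\log C'$. For large $C'$, the second term in the bracket of \eqref{main} is thus at most half of the first. $\Box$

\medskip
We also explain why $p<2$ is impossible in \eqref{main}. Suppose that \eqref{eta} holds and that a minimizer $u$ is superconducting in the bulk, in the sense that $\sum_{\text{windows}}\int\chi_j^R\rho\ge c_0V$. Fix $k\in\Sigma$, and let $u_{s,\theta}$ be obtained from $u$ by multiplying $\Psi$ by $1+s\phi(x)\cos(k\cdot x+\theta)$. Here $\phi$ is a Lipschitz cutoff with compact support in $\Omega$, equal to $1$ on the windows. The energy of $u_{s,\theta}$ is a polynomial in $s$ with a minimum at $s=0$, so it exceeds $\E(u)$ by at most $Cs^2V$ for $0<s\le1$. The average over $\theta$ of $e^{-i\theta}\hat\rho_j(k)$, computed for $u_{s,\theta}$, equals $s\int\chi_j^R\rho$. Hence $m_R(u_{s,\theta})\ge c_0s$ for some $\theta$. For small $s$ and large $R$ this is incompatible with $p<2$.

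\section{Estimates on the response}\label{sec:resp}

This section contains the proof of Theorem \ref{thm:resp}. We cut $h$ into pieces of size $\ell$ and show that their signs can be changed freely, at a cost $\ell^{-2}$ per unit volume. With random signs the pieces can be absorbed into the noise. This bounds the response to a weak potential by the response to a stronger one, and we then iterate.

\subsection{Deformations}

\begin{lemma}\label{lem:def}
Let $\ell\ge1$, and let $Z\in C_c^\infty(\Omega;\R^d)$ be divergence free with $|D^nZ|\le\Lambda\ell^{-n}$ for $n=0,1,2$. Let $\Phi_s$ be its flow. If $h$ vanishes outside $\Omega$ and $|h|\le1$, then
\[
G(h)\le\tfrac12G(h\circ\Phi_{-1})+\tfrac12G(h\circ\Phi_1)+CV\ell^{-2},
\]
where $C$ depends also on $\Lambda$.
\end{lemma}

\begin{proof}
Define $W_s$ by $W_s(f)=W(f\circ\Phi_s)$. It is again a white noise, because $\Phi_s$ preserves volume. Put
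\[
\zeta_s=U*(\delta W_s+h\circ\Phi_{-s}),\qquad\text{so that}\qquad \Ex F(\zeta_s)=\Ex F(\delta\eta)-G(h\circ\Phi_{-s}).
\]
We must therefore show that
\begin{equation}\label{second}
\Ex\big[F(\zeta_1)+F(\zeta_{-1})-2F(\zeta_0)\big]\le CV\ell^{-2}.
\end{equation}
Let $u\in\cC'$ and $u_s=(\Phi_s)_*u$, as in \eqref{push}. Then $u_s\in\cC'$, and its density is $\rho_s=\rho\circ\Phi_{-s}$.

We first estimate $\E^0$. With $D_s=D\Phi_s(y)$, the substitution $x=\Phi_s(y)$ gives, for $d=3$,
\[
\E^0(u_s)=\frac12\int_\Omega\Big\{|(D_s^{-1})^T\nabla_A\Psi|^2+|D_s\curl A-H|^2+\frac{\kappa^2}2(1-\rho)^2\Big\}dy .
\]
For $d=2$ the same holds with $\curl A$ in place of $D_s\curl A$. From $\partial_sD_s=DZ(\Phi_s)D_s$ we get $|\partial_s^nD_s^{\pm1}|\le C\ell^{-n}$ for $n=0,1,2$ and $|s|\le1$. Any function $f$ satisfies $|f(1)+f(-1)-2f(0)|\le\sup_{|s|\le1}|f''(s)|$. Hence
\begin{equation}\label{elastic}
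\E^0(u_1)+\E^0(u_{-1})-2\E^0(u)\le C\ell^{-2}\big(\E^0(u)+V\big).
\end{equation}

We turn to the potential term. Let $U_s(y,y')=U(\Phi_s(y)-\Phi_s(y'))$. The same substitution gives
\[
\int_\Omega\zeta_s\rho_s=\int_\Omega\rho(y)\,\zeta_s(\Phi_s(y))\,dy,\qquad
\zeta_s(\Phi_s(y))=\delta W\big(U_s(y,\cdot)\big)+\int U_s(y,y')h(y')\,dy'.
\]
For a vector field $X$ write $[X]=X(\Phi_s(y))-X(\Phi_s(y'))$. Then
\[
\partial_s^2U_s=D^2U\big([Z],[Z]\big)+\nabla U\cdot[(Z\cdot\nabla)Z],
\]
with the derivatives of $U$ evaluated at $\Phi_s(y)-\Phi_s(y')$. This expression vanishes unless $|\Phi_s(y)-\Phi_s(y')|\le1$. In that case $|y-y'|\le1+2\Lambda$, $|[Z]|\le C\ell^{-1}$ and $|[(Z\cdot\nabla)Z]|\le C\ell^{-2}$. Therefore
\[
|U_1+U_{-1}-2U_0|\le C\ell^{-2}\one_{\{|y-y'|\le1+2\Lambda\}}.
\]
Since $\delta\le1$ and $|h|\le1$, the random field $\omega=\zeta_1\circ\Phi_1+\zeta_{-1}\circ\Phi_{-1}-2\zeta_0$ satisfies $\Ex\,\omega(y)^2\le C\ell^{-4}$. It does not depend on $u$, and
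\begin{equation}\label{noise}
\int_\Omega\big(\zeta_1\rho_1+\zeta_{-1}\rho_{-1}-2\zeta_0\rho\big)=\int_\Omega\omega\rho\le M_1V^{1/2}\|\omega\| .
\end{equation}

For a fixed realization of $W$, let $u$ run through a minimizing sequence for $F(\zeta_0)$. Comparison with $u_0$ gives $\limsup\E^0(u)\le MV+2M_1V^{1/2}\|\zeta_0\|$. We use $u_{\pm1}$ as competitors for $F(\zeta_{\pm1})$. By \eqref{elastic} and \eqref{noise},
\[
F(\zeta_1)+F(\zeta_{-1})-2F(\zeta_0)\le C\ell^{-2}\big(V+V^{1/2}\|\zeta_0\|\big)+M_1V^{1/2}\|\omega\| .
\]
Since $\Ex\|\zeta_0\|\le CV^{1/2}$ and $\Ex\|\omega\|\le C\ell^{-2}V^{1/2}$, this proves \eqref{second}.
\end{proof}

\subsection{Change of signs}

Let $\ell\ge\ell_0$, $h\in\cP(\ell)$ and $0<t\le1/N$. Put $f_j=Nt\,\chi_j^\ell h$. Fix a colour, and let $J$ be the finite set of indices $j$ of that colour with $\|f_j\|\ne0$. The cubes $Q(\ell j,5\ell/2)$, $j\in J$, are disjoint. By (P1) they lie in $\Omega$.

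\begin{lemma}\label{lem:sign}
For every choice of signs $\sigma_j\in\{\pm1\}$,
\[
G\Big(\sum_{j\in J}f_j\Big)\le G\Big(\sum_{j\in J}\sigma_jf_j\Big)+CV\big(\ell^{-2}+t\ell^{-1}\big).
\]
\end{lemma}

\begin{proof}
Fix $\phi\in C_c^\infty(Q(0,5/2))$ with $\phi=1$ on $Q(0,2)$. For $v\in\R^d$ define the vector field $Z^v$ by
\[
Z^v_a(x)=\frac1{d-1}\sum_{b=1}^d\partial_b\big[\phi(x)(v_ax_b-v_bx_a)\big].
\]
It is divergence free, by antisymmetry, and it equals $v$ on $Q(0,2)$. Let $v_j$ be the vector given by (P2) for $y=\ell j$. We apply Lemma \ref{lem:def} to the function $\sum_{j\in J} f_j$ and the field
\[
Z(x)=\sum_{j\in J:\ \sigma_j=-1}Z^{v_j}(x/\ell-j).
\]
The constant $\Lambda$ depends only on $d$ and $v_0$.

If $\sigma_j=1$, the flow fixes $Q(\ell j,\ell)$ pointwise. If $\sigma_j=-1$, then $\Phi_{\pm1}$ translates this cube by $\pm v_j$, because $|v_j|\le\ell$. Hence
\[
\Big(\sum_{j\in J}f_j\Big)\circ\Phi_{\mp1}=\sum_{\sigma_j=1}f_j+\sum_{\sigma_j=-1}f_j(\cdot\mp v_j).
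\]
The function $f_j(\cdot\mp v_j)+f_j$ vanishes outside $Q(\ell j,2\ell)$. On that cube, (P2) and the Lipschitz bound for $\chi_j^\ell$ show that its modulus is at most $4Ntv_0/\ell$. So both transported functions are within $CtV^{1/2}/\ell$ of $\sum\sigma_jf_j$ in $L^2(\Omega)$, and \eqref{G} finishes the proof.
\end{proof}

\subsection{Absorption into the disorder}

Let $\gamma_j$ be independent standard normal variables, independent of $W$, and let $\Ex_\gamma$ denote the average over them. Convexity alone would give the next lemma with a factor $\lambda^{-1}$. The presence of the disorder improves it to $2\lambda^{-2}$.

\begin{lemma}\label{lem:abs}
Let $\{g_j\}$ be a finite orthogonal family of non-zero real functions in $L^2(\Omega)$. Let $\lambda\ge2$, and assume $\lambda\|g_j\|\le\delta$ for all $j$. Then
\[
\Ex_\gamma G\Big(\sum_j\gamma_jg_j\Big)\le\frac2{\lambda^2}\,\Ex_\gamma G\Big(\lambda\sum_j\gamma_jg_j\Big).
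\]
\end{lemma}

\begin{proof}
Write $g_j=b_je_j$ with $b_j=\|g_j\|$. Decompose $W=W^\perp+\sum_j\xi_je_j$, where the $\xi_j=W(e_j)$ are independent standard normal variables, independent of $W^\perp$. For $\mathbf r=(r_j)$ put
\[
\Gamma(\mathbf r)=-\Ex F\Big(\delta U*W^\perp+\sum_jr_j\xi_j\,U*e_j\Big).
\]
This function is convex, because $F$ is concave. It is even in each $r_j$, so it is non-decreasing in each $r_j\ge0$.

Let $\mathbf r^{(s)}$ have components $r^{(s)}_j=(\delta^2+s^2b_j^2)^{1/2}$. The variable $\delta\xi_j+s\gamma_jb_j$ has the same law as $r_j^{(s)}\xi_j$. Hence
\[
\Ex_\gamma G\Big(s\sum_j\gamma_jg_j\Big)=\Gamma(\mathbf r^{(s)})-\Gamma(\mathbf r^{(0)}).
\]
Since $\lambda b_j\le\delta$, we have
\[
r_j^{(1)}-\delta\le\frac{b_j^2}{2\delta},\qquad r_j^{(\lambda)}-\delta=\frac{\lambda^2b_j^2}{r_j^{(\lambda)}+\delta}\ge\frac{\lambda^2b_j^2}{4\delta}.
\]
So, with $\theta=2/\lambda^2\le1$, we have $\mathbf r^{(1)}\le(1-\theta)\mathbf r^{(0)}+\theta\mathbf r^{(\lambda)}$ in every component. Monotonicity and convexity give $\Gamma(\mathbf r^{(1)})-\Gamma(\mathbf r^{(0)})\le\theta\,[\Gamma(\mathbf r^{(\lambda)})-\Gamma(\mathbf r^{(0)})]$.
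\end{proof}

\subsection{Iteration over scales}

For $t>0$ and $\ell\ge1$ define
\[
g(t,\ell)=\frac1V\sup_{h\in\cP(\ell)}G(th).
\]
This function is non-decreasing in $t$ and non-increasing in $\ell$. By \eqref{G} it satisfies $0\le g(t,\ell)\le Ct$.

\begin{proposition}\label{prop:rec}
For $\ell\ge\ell_0$, $0<t\le t_\ell/(4N)$ and $K\ge1$,
\begin{equation}\label{rec}
g(t,\ell)\le C\ell^{-2}+C\Big(\frac t{t_\ell}\Big)^2\Big[g(2Kt_\ell,\ell)+t_\ell\,e^{-K^2/8}\Big].
\end{equation}
\end{proposition}

\begin{proof}
Let $h\in\cP(\ell)$ and $f_j=Nt\chi_j^\ell h$. The function $th$ is the average, over the $N$ colours, of the sums $\sum_{j\in J}f_j$. By convexity it suffices to bound $V^{-1}G(\sum_{j\in J}f_j)$ for each colour.

Note that $t\le t_\ell/(4N)\le1/N$. Also $t/\ell\le\delta\ell^{-d/2-1}\le\ell^{-2}$. We apply Lemma \ref{lem:sign} with $\sigma_j=\operatorname{sign}\gamma_j$ and average. With $a=\sqrt{\pi/2}$, the conditional mean of $a\gamma_j$ given the signs is $\sigma_j$. So Jensen's inequality gives
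\begin{equation}\label{step1}
G\Big(\sum_{j\in J}f_j\Big)\le\Ex_\gamma G\Big(\sum_{j\in J}\gamma_jaf_j\Big)+CV\ell^{-2}.
\end{equation}

The functions $g_j=af_j$ have disjoint supports, and $\|g_j\|\le aNt\ell^{d/2}$. Put $\lambda=t_\ell/(2Nt)\ge2$. Then $\lambda\|g_j\|\le a\delta/2\le\delta$, and Lemma \ref{lem:abs} gives
\begin{equation}\label{step2}
\Ex_\gamma G\Big(\sum_{j\in J}\gamma_jaf_j\Big)\le8N^2\Big(\frac t{t_\ell}\Big)^2\,\Ex_\gamma G\Big(\frac a2\,t_\ell\sum_{j\in J}\gamma_j\chi_j^\ell h\Big).
\end{equation}

We now remove the terms with $|\gamma_j|>K$. Since $\Ex_\gamma[\gamma_j^2\one_{\{|\gamma_j|>K\}}]\le Ce^{-K^2/4}$, by \eqref{G} this changes the last average by at most $CVt_\ell e^{-K^2/8}$. The remaining argument of $G$ is $2Kt_\ell\cdot\frac12\varphi h$, where
\[
\varphi=\frac a{2K}\sum_{j\in J}\gamma_j\one_{\{|\gamma_j|\le K\}}\chi_j^\ell .
\]
The function $\varphi$ is $2/\ell$-Lipschitz and $|\varphi|\le1$. For $x$ and $v$ as in (P2) we therefore have
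\[
|(\varphi h)(x+v)+(\varphi h)(x)|\le|h(x+v)+h(x)|+|\varphi(x+v)-\varphi(x)|\le4v_0/\ell .
\]
Thus $\frac12\varphi h\in\cP(\ell)$, and $G(Kt_\ell\varphi h)\le Vg(2Kt_\ell,\ell)$. Together with \eqref{step1} and \eqref{step2} this gives \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resp}]
We measure lengths in units of $R_c$. For $y\ge1$ put
\[
Y(y)=R_c^2\,g(t_{yR_c},yR_c),\qquad\text{where}\quad t_{yR_c}=R_c^{-2}y^{-d/2}.
\]
Then $Y$ is non-increasing and $0\le Y\le C$. We have to prove that $Y(y)\le Cy^{-2+\eps}$. We first claim that, for $y\ge2$ and $\ell_0\le z\le y$,
\begin{equation}\label{Yrec}
Y(y)\le C_3z^{-2}+C_3(z/y)^d(\log y)\,Y(z).
\end{equation}

Put $K=4\sqrt{\log y}$, $\ell=(2K)^{2/d}zR_c$ and $t=t_{yR_c}$. Then $\ell\ge zR_c\ge\ell_0$, and
\[
2Kt_\ell=t_{zR_c},\qquad (t/t_\ell)^2=64\,(z/y)^d\log y,\qquad e^{-K^2/8}=y^{-2}.
\]
If $t/t_\ell>1/(4N)$, then $(z/y)^d\log y\ge c$, and \eqref{Yrec} follows from $Y(y)\le Y(z)$. If $t/t_\ell\le1/(4N)$, then $zR_c\le\ell\le yR_c$. Monotonicity of $g$ and Proposition \ref{prop:rec} then give
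\[
g(t,yR_c)\le g(t,\ell)\le C(zR_c)^{-2}+C(t/t_\ell)^2\,g(t_{zR_c},zR_c)+Ct_\ell\,y^{-2}.
\]
Since $R_c^2t_\ell\le1$ and $y\ge z$, multiplication by $R_c^2$ yields \eqref{Yrec}.

Now take $z=y^{1-\eps/2}$ and put $X(y)=y^{2-\eps}Y(y)$. Then \eqref{Yrec} becomes
\[
X(y)\le C_3+C_3\,(\log y)\,y^{-\frac\eps2(d-2+\eps)}X(z).
\]
As $d\ge2$, there is a constant $y_1\geq 2$ such that for $y\ge y_1$ we have $\ell_0\le z\le y/2$ and $X(y)\le C_3+\frac12X(z)$. On $[1,y_1]$ we have $X\le Cy_1^2$. By induction over the intervals $[1,2^ny_1]$, we conclude that $X\le\max\{Cy_1^2,2C_3\}$ on $[1,\infty)$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:entire}}

The boundary values of a ground state on a large cube depend on the disorder. We show that, at a small cost in energy, they can be replaced by boundary values from a finite non-random list. Theorem \ref{thm:main} then applies.

Fix an integer $M'$ and consider ground states of energy density less than $M'$. There are countably many choices of $M'$, and constants may now depend on it. Let $L$ be an integer. By \eqref{eta} and the Borel--Cantelli lemma, almost surely $\int_{Q_{2L}}\eta^2\le CL^d$ for all large $L$. For each ground state $u$ under consideration, $\E^0_{Q_{2L}}(u)\le CL^d$ for all large $L$.

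\medskip
\emph{A finite list of boundary data.} After a gauge transformation on $Q_{2L}$, the field $A$ is divergence free and tangent to $\partial Q_{2L}$. The Friedrichs inequality for convex domains (see \cite[Ch.~I, \S3]{GR}) gives $\|\nabla A\|_{L^2}+L^{-1}\|A\|_{L^2}\le C\|\curl A\|_{L^2}$ on $Q_{2L}$. Hence $L^{-1}A(L\,\cdot)$ lies in a fixed ball of $H^1(Q_2;\R^d)$, and this ball is compact in $L^2$. For each integer $n\ge2$, fix a finite subset $\mathcal A_n$ of the ball which is $n^{-2}$-dense in $L^2$. Then there is $\alpha\in\mathcal A_n$ such that $A_\alpha=L\,\alpha(\cdot/L)$ satisfies
\begin{equation}\label{net}
\int_{Q_{2L}}|A-A_\alpha|^2\le n^{-4}L^{d+2},\qquad\int_{Q_{2L}}|\curl A_\alpha|^2\le CL^d .
\end{equation}

Let $L_i=(1+i/n)L$. For $1\le i\le n-1$ and $\alpha\in\mathcal A_n$, let $\cC_{L,i,\alpha}$ be the set of states on $Q_{L_i}$ which equal $(0,A_\alpha)$ outside a compact subset. These sets are admissible, with a constant $M$ independent of $L,n,i,\alpha$. For fixed $n$ and $R$, the exceptional probabilities in Theorem \ref{thm:main} are summable over $L,i,\alpha$. So, almost surely, for all integers $n,R\ge2$ and all $L$ larger than a random threshold depending on $n$ and $R$, inequality \eqref{main} holds for all the sets $\cC_{L,i,\alpha}$.

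\medskip
\emph{Gluing.} Let $L\ge n$ be large, and put
\[
e=|\nabla_A\Psi|^2+|\curl A|^2+|\curl A_\alpha|^2+|\Psi|^4+\eta^2+1 .
\]
Then $\int_{Q_{2L}}e\le CL^d$. Each point lies in at most two of the shells $S_i=Q_{L_{i+1}}\setminus Q_{L_{i-1}}$. So we can choose $i\in\{1,\dots,n-1\}$ with $\int_{S_i}e\le CL^d/n$. Put $\Omega=Q_{L_i}$.

Let $\tau(x)=n\,\big|\max_a|x_a|-L_i\big|/L$. Take cutoffs $\theta_1,\theta_2$, with values in $[0,1]$ and gradients at most $4n/L$, such that
\[
\theta_2=\begin{cases}0,&\tau\le1/4,\\1,&\tau\ge1/2,\end{cases}\qquad
\theta_1=\begin{cases}0,&\tau\le1/2,\\1,&\tau\ge3/4.\end{cases}
\]
Define
\[
\tilde u=(\tilde\Psi,\tilde A)=\big(\theta_1\Psi,\ \theta_2A+(1-\theta_2)A_\alpha\big).
\]
This state equals $u$ outside a compact subset of the interior of $S_i$, and it equals $(0,A_\alpha)$ near $\partial\Omega$. Since $\tilde A=A$ where $\theta_1\ne0$,
\begin{align*}
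\nabla_{\tilde A}\tilde\Psi&=\theta_1\nabla_A\Psi+\Psi\nabla\theta_1,\\
\curl\tilde A&=\theta_2\curl A+(1-\theta_2)\curl A_\alpha+\nabla\theta_2\times(A-A_\alpha).
\end{align*}
On $S_i$, the integrands of $\E(u)$ and $\E(\tilde u)$ are therefore bounded in modulus by $Ce+Cn^2L^{-2}|A-A_\alpha|^2$. With \eqref{net} this gives
\begin{equation}\label{glue}
\E_{Q_{2L}}(\tilde u)\le\E_{Q_{2L}}(u)+CL^d/n .
\end{equation}

Any $u'\in\cC_{L,i,\alpha}$, extended by $\tilde u$ outside $\Omega$, is a competitor for $u$ on $Q_{2L}$. Hence $\E_{Q_{2L}}(u)\le\E_\Omega(u')+\E_{Q_{2L}\setminus\Omega}(\tilde u)$. Combining this with \eqref{glue}, we find
\[
\E_\Omega(\tilde u)\le\inf_{\cC_{L,i,\alpha}}\E_\Omega+CL^d/n .
\]

\medskip
\emph{Conclusion.} Inequality \eqref{main} for $\tilde u|_\Omega\in\cC_{L,i,\alpha}$ now gives
\[
c\,\min\{m_{R,\Omega}(\tilde u),1\}^p\le C(R_c/R)^{d/2}\sqrt{\log R}+CR_c^2/n .
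\]
On $Q_L$ we have $\tilde u=u$, and every window of $Q_L$ is a window of $\Omega$. So $m_{R,Q_L}(u)\le2^dm_{R,\Omega}(\tilde u)$. Also $m_{R,Q_L}(u)\le|Q_L|^{-1}\int_{Q_L}\rho\le C$. Letting first $L\to\infty$ and then $n\to\infty$, we obtain the first assertion along the integers. It extends to real $L$ because $m_{R,Q_L}\le(\lceil L\rceil/L)^d\,m_{R,Q_{\lceil L\rceil}}$.

Finally, the sum of the $\chi_j^R$ over the windows of $Q_L$ equals $1$ except within distance $3R$ of $\partial Q_L$. By the Schwarz inequality,
\[
\sup_{k\in\Sigma}\frac1{|Q_L|}\Big|\int_{Q_L}\rho\,e^{-ik\cdot x}dx\Big|\le m_{R,Q_L}(u)+C(R/L)^{1/2}.
\]
Letting $L\to\infty$ and then $R\to\infty$ proves \eqref{nobragg}. $\Box$

\end{document}
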